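\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newcommand{\Z}{\mathbb{Z}}

\title{Plane Graphs of Degree 3 with Optimal Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how closely the distances in a plane graph can follow Euclidean distances, and determine the order of the best additive error under three conventions for the edge lengths.
\begin{enumerate}
\item If every edge has length 1, then we construct an infinite plane graph of degree 3 in which any two vertices at Euclidean distance $D$ are at distance $D\pm O(\log D)$. We prove that this is optimal among all planar graphs. In particular, no planar graph with unit edges approximates the Euclidean plane with bounded additive error.
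\item If edges have their Euclidean lengths, then any $n$ points in a square of area $n$ have a plane spanner of degree 3 with $O(n)$ Steiner points, total length $O(n)$, and additive error $O(\log n)$. For a square grid, every network of total length $O(n)$ has error $\Omega(\log n)$, even on average.
\item If the edges of the infinite grid may be given arbitrary nonnegative weights, then the error can be bounded by a constant. The previous bound was $O(D^{8/9})$.
\end{enumerate}
\end{abstract}

\section{Introduction}

Let $G$ be a graph whose vertices are points in the plane and whose edges have nonnegative lengths. We write $|uv|$ for the Euclidean distance and $|uv|_G$ for the distance in $G$. The graph is \emph{plane} if its edges are non-crossing line segments, and its \emph{degree} is the largest degree of a vertex. Spanners are usually judged by their \emph{stretch factor}, the largest ratio $|uv|_G/|uv|$. Here we use a finer measure: the \emph{additive error} of a pair $u,v$ is the absolute value of $|uv|_G-|uv|$.

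Chew~\cite{Chew} showed that plane graphs achieve a constant stretch factor on every point set, and Kanj \emph{et al.}~\cite{KPT} obtained stretch factor 20 with degree 4. Biniaz \emph{et al.}~\cite{Biniaz} studied degree 3, the smallest possible. They treated convex position and non-uniform grids, and showed that linearly many Steiner points reduce the degree of a plane spanner to 3 at an arbitrarily small loss. On the integer grid the best stretch factor for degree 3 is $1+\sqrt2$~\cite{DG,GP}. Bhore \emph{et al.}~\cite{Bhore} obtained stretch factor $1+\epsilon$ with $O(n/\epsilon^{3/2})$ Steiner points. Each of these bounds permits a detour proportional to the distance travelled. We ask how small the detour can be in a plane graph with a bounded number of vertices per unit area.

This question has its own history. Pach, Pollack, and Spencer~\cite{PPS} constructed graphs on $\Z^2$, with crossings, whose edge counts approximate large distances within a factor $1+\epsilon$, and asked whether a bounded additive error is possible; see also Benjamini~\cite{Benjamini}. Burago and Ivanov~\cite{BI} achieved bounded error with a weighted graph of bounded degree, without requiring planarity. For plane graphs less was known. Radin and Sadun~\cite{RS} proved that the pinwheel tiling has error $o(D)$ at distance $D$. Cai \emph{et al.}~\cite{Cai} posed the \emph{squishy grid problem} of assigning weights to the edges of $\Z^2$, and obtained error $O(D^{8/9})$. For $n$ points in a square of area $n$, Aldous and Kendall~\cite{AK} used random lines to build networks of length $O(n)$ with \emph{average} error $O(\log n)$. For well-distributed points they proved the lower bound $\Omega(\sqrt{\log n})$.

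Our main result is that the optimal error of a planar graph with unit edges is $\Theta(\log D)$. Section~\ref{sec:upper} gives the construction, which has degree 3. Section~\ref{sec:lower} gives the lower bound, which allows any degree and any number of additional vertices. In Section~\ref{sec:euclid} we prove tight logarithmic bounds for Euclidean edge lengths; for grids this closes the gap left in~\cite{AK}. In Section~\ref{sec:final} we solve the squishy grid problem with constant error. The spanners in this paper use Steiner points; we do not study the Steiner-free problem of~\cite{Biniaz}.

\section{Preliminaries}

Logarithms are to base 2. For $z\in\Z^2$, the \emph{cell} $z$ is the unit square with lower left corner $z$. Suppose that some cells are \emph{marked}. A \emph{monotone path} is a path in $\Z^2$ with steps $(1,0)$, $(0,1)$, and $(1,1)$, where a diagonal step may only be taken across a marked cell. Its \emph{cost} is the number of its non-diagonal steps.

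The following standard fact is obtained by exchanging the ends of two paths.

\begin{observation}\label{obs:exchange}
If a shortest path from $s$ to $u$ and a shortest path from $s'$ to $u'$ share a vertex, then $|su'|_G-|su|_G\le |s'u'|_G-|s'u|_G$.
\end{observation}

We also need a variant of Schmidt's theorem on irregularities of distribution~\cite{Schmidt}. Hal\'asz's proof~\cite{Halasz} extends to this variant; the details are in Appendix~\ref{app}.

\begin{lemma}\label{lem:halasz}
Let $\Phi$ be a smooth function on $[0,1]^2$ with $0<\kappa\le|\partial_x\partial_y\Phi|\le3\kappa$. Let $\Psi$ be a bounded measurable function on $[0,1]^2$, and let $Z$ be a set of at most $N$ points, $N\ge2$. Suppose that on every open axis-parallel rectangle that avoids $Z$, the function $\Psi$ is the sum of a function of $x$ and a function of $y$. Then
\[
\sup|\Psi-\Phi|\ge \frac{\kappa\log N}{8000\,N}.
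\]
\end{lemma}

\section{Plane Graphs of Degree 3 with Unit Edges}\label{sec:upper}

In this section we prove the upper bound for unit edges.

\begin{theorem}\label{thm:upper}
There is an infinite plane graph $G$ of degree 3 such that, when every edge is given length 1, any two vertices $u,v$ satisfy
\[
\bigl|\,|uv|_G-|uv|\,\bigr|=O(\log(2+|uv|)).
\]
The vertex set of $G$ contains a triangular lattice, and every unit disk contains $O(1)$ vertices.
\end{theorem}

We derive it from a statement about marked cells, whose proof occupies Subsections~\ref{sec:wires} and~\ref{sec:marking}.

\begin{theorem}\label{thm:grid}
There are a set of marked cells and a pseudometric $\delta$ on $\Z^2$ with the following properties, where $a,b\ge0$.
\begin{enumerate}
\item[(a)] $\delta(u,v)=1$ for every grid edge $uv$, and $\delta(z,z+(1,1))=0$ for every marked cell $z$.
\item[(b)] If $v-u=(a,-b)$, then $\delta(u,v)=a+b$.
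\item[(c)] If $v-u=(a,b)$, then some monotone path from $u$ to $v$ has cost $\delta(u,v)$, and
\[
\delta(u,v)=4\sqrt{a^2+ab+b^2}-3(a+b)+O(\log(2+a+b)).
\]
\end{enumerate}
\end{theorem}

\subsection{From Marked Cells to Degree 3}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We add shortcuts to a honeycomb, and then remove the crossings and the high degrees that they cause. Indices are taken modulo 3, and $e_1,e_2,e_3$ are the unit vectors of $\Z^3$.

\medskip\noindent\emph{A honeycomb with diagonals.}
Take the points of $\Z^3$ with coordinate sum 0 or 1, and join two of them if they differ by a unit vector. Projection along $(1,1,1)$ draws this graph as a regular honeycomb. The points of sum 0 form a triangular lattice $\Lambda$, and we scale the drawing so that $\Lambda$ has spacing 8. Each $h\in\Z^3$ of sum $-1$ determines a hexagon, with corners $h+e_i$ and $h+e_i+e_{i+1}$ for $i=1,2,3$.

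Give every side length 4. Whenever the cell $(h_i,h_{i+1})$ is marked, add an edge of length 8 between the opposite corners $h+e_{i+2}$ and $h+e_i+e_{i+1}$. Call these edges \emph{diagonals}, and call the resulting graph $G_0$. Define
\[
\delta^*(u,v)=2\sum_{i=1}^3\delta\bigl((u_i,u_{i+1}),(v_i,v_{i+1})\bigr).
\]
By (a) and (b), this pseudometric equals 4 on every side and $2(0+2+2)=8$ on every diagonal. Hence $|uv|_{G_0}\ge\delta^*(u,v)$.

Let $u,v\in\Lambda$. After exchanging $u$ and $v$ if necessary, there is an $i$ with
\[
v-u=ae_i+be_{i+1}-(a+b)e_{i+2},\qquad a,b\ge0 .
\]
Then $|uv|=8\sqrt{a^2+ab+b^2}$. Put $d=\delta((u_i,u_{i+1}),(v_i,v_{i+1}))$. By (b) and (c),
\[
\delta^*(u,v)=2d+6(a+b)=|uv|+O(\log(2+|uv|)).
\]

Take the monotone path of cost $d$ given by (c). It has $(a+b-d)/2$ diagonal steps. We lift it to $G_0$, returning to $\Lambda$ after each step.
\begin{itemize}
\item A non-diagonal step becomes the side $+e_i$ or $+e_{i+1}$, followed by the side $-e_{i+2}$. The length is 8.
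\item A diagonal step from $w\in\Lambda$ becomes the diagonal from $w$ to $w+e_i+e_{i+1}-e_{i+2}$, followed by the side $-e_{i+2}$. This diagonal is present in the hexagon $h=w-e_{i+2}$. The length is 12.
\end{itemize}
The lifted path has length $8d+6(a+b-d)=\delta^*(u,v)$. Thus $|uv|_{G_0}=\delta^*(u,v)$ on $\Lambda$.

\medskip\noindent\emph{Replacing the diagonals.}
Say that the hexagon $h$ \emph{owns} the three sides from $h+e_i$ to $h+e_i+e_{i+1}$. Every side has exactly one owner, and every corner of a hexagon lies on exactly one side owned by it. A corner is \emph{active} in a hexagon if it is an endpoint of one of its diagonals. In each hexagon that has diagonals, delete them, add a vertex $o$ at the center, and treat each owned side as follows.
\begin{itemize}
\item If both endpoints are active, join $o$ to the midpoint by an edge of length 2.
\item If exactly one endpoint is active, join $o$ by an edge of length 3 to the point of the side at length 1 from that endpoint.
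\item If neither endpoint is active, add nothing.
\end{itemize}
The new graph is plane and has degree 3.

Consider a path between two honeycomb vertices that has no honeycomb vertex in its interior. Either it is a side, or it passes through one center $o$. In the latter case, each of its two parts has length 4 if it ends at an active corner, and length 6 otherwise. Opposite corners are both active or both inactive. So the endpoints of each deleted diagonal are still joined by a path of length 8. No distance decreases, because in $G_0$ any two corners of a hexagon are within distance 12, and within distance 8 unless they are opposite and inactive. Distances between honeycomb vertices are therefore unchanged.

Finally, subdivide each edge of length $\ell$ into $\ell$ edges, and call the result $G$. Each hexagon contains $O(1)$ vertices, all within $O(1)$ of a point of $\Lambda$ in both metrics. The theorem follows.
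\end{proof}

\subsection{Wires}\label{sec:wires}

Fix a set of marked cells. In every cell draw two directed segments between midpoints of its sides. In an unmarked cell they go from bottom to top and from left to right, and they cross. In a marked cell they go from bottom to right and from left to top, and they do not cross. The segments link up into curves, which we call \emph{wires}. Each wire meets each line $x+y=c$ exactly once, and so has a left side and a right side. Each grid edge is crossed by exactly one wire. These curves are the ``seaweeds'' of Tiskin~\cite{Tiskin}, and the last assertion of the next lemma is a basic fact of his theory.

\begin{lemma}\label{lem:wires}
Let $\delta(u,v)$ be the number of wires separating $u$ from $v$. Then $\delta$ is a pseudometric satisfying (a) and (b). If any two wires cross at most once, and $v-u=(a,b)$ with $a,b\ge0$, then some monotone path from $u$ to $v$ has cost $\delta(u,v)$.
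\end{lemma}

\begin{proof}
The triangle inequality and (a) are immediate. A path with steps $(1,0)$ and $(0,-1)$ crosses wires only from left to right, so it crosses each at most once. This proves (b), and also the last assertion when $ab=0$.

For $a,b\ge1$ use induction on $a+b$. Consider the cell with upper right corner $v$. If it is marked, let the last step be its diagonal. Otherwise let $\omega$ be its vertical wire and $\omega'$ its horizontal wire. The point $v$ is to the right of $\omega$ and to the left of $\omega'$. Before reaching this cell, $\omega$ runs to the right of $\omega'$, since they cross only once. Hence $u$ cannot be both to the right of $\omega$ and to the left of $\omega'$, and one of the two wires separates $u$ from $v$. Let the last step cross that wire. It starts at a point $v'$ with $\delta(u,v')=\delta(u,v)-1$.
\end{proof}

A \emph{bundle} is a set of pairwise non-crossing wires. A \emph{counting function} of a bundle is a map $h:\Z^2\to\Z$ that increases by 1 along every grid edge crossing a wire of the bundle from left to right, and does not change along edges that cross other wires. The wires of a bundle are ordered from left to right, and $h$ numbers them consecutively. This has two consequences.

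\begin{observation}\label{obs:bundle}
Exactly $|h(v)-h(u)|$ wires of the bundle separate $u$ from $v$. For $0<\rho<1$, the functions $\lfloor\rho h\rfloor$ and $h-\lfloor\rho h\rfloor$ are counting functions of two bundles that partition it.
\end{observation}

\subsection{Proof of Theorem~\ref{thm:grid}}\label{sec:marking}

The construction imitates the classical approximation of a circular arc by repeatedly cutting the corners of a circumscribed polygon. Each side of the polygon is represented by wires. To cut a corner, we take some wires from the two adjacent sides and undo all crossings between them.

Let $T(x,y)=(4x+2y,\,2\sqrt3\,y)$, so that $|T(a,b)|=4\sqrt{a^2+ab+b^2}$. Define the linear functions
\[
\lambda_\theta(z)=\langle Tz,(\cos\theta,\sin\theta)\rangle,\qquad
\tau_\theta(z)=\langle Tz,(\sin\theta,-\cos\theta)\rangle .
\]
If $\alpha=\mu-\varphi$ and $\beta=\mu+\varphi$, then
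\begin{equation}\label{eq:trig}
\tau_\alpha+\tau_\beta=2\cos\varphi\cdot\tau_\mu,\qquad
\lambda_\alpha-\lambda_\beta=2\sin\varphi\cdot\tau_\mu .
\end{equation}
Put $\varphi_k=\pi/(6\cdot2^k)$ and $t_k=\frac12\tan\varphi_k$.

We mark cells in stages $k=0,1,2,\dots$. At stage $k$, the interval $[0,\pi/3]$ is divided into $2^k$ intervals of length $2\varphi_k$. The wires are partitioned into bundles, two bundles $X_I,Y_I$ for each interval $I$, and each bundle $P$ has a counting function $h_P$. The bundles are ordered by their intervals, with $X_I$ before $Y_I$. We maintain two invariants.
\begin{enumerate}
\item[(I1)] In every unmarked cell, the vertical wire belongs to a strictly later bundle than the horizontal wire.
\item[(I2)] For $I=[\alpha,\beta]$ we have $|h_{X_I}-t_k\tau_\alpha|\le4$ and $|h_{Y_I}-t_k\tau_\beta|\le4$ on all of $\Z^2$.
\end{enumerate}
By (I1), at each crossing the later wire passes from the right of the earlier wire to its left. So any two wires cross at most once.

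At stage 0 no cell is marked. The bundle $X$ consists of the horizontal wires, with $h_X=-y=t_0\tau_0$. The bundle $Y$ consists of the vertical wires, with $h_Y=x=t_0\tau_{\pi/3}$.

To pass from stage $k$ to stage $k+1$, let
\[
\rho=t_{k+1}/t_k=\tfrac12(1-\tan^2\varphi_{k+1})\in(0.46,\,0.5).
\]
For each interval $I=[\alpha,\beta]$, with halves $I_1=[\alpha,\mu]$ and $I_2=[\mu,\beta]$, do the following.
\begin{enumerate}
\item Split $X_I$ into a bundle $X_{I_1}$ with counting function $\lfloor\rho h_{X_I}\rfloor$ and a remainder $X'$. Split $Y_I$ into a bundle $Y_{I_2}$ with counting function $\lfloor\rho h_{Y_I}\rfloor$ and a remainder $Y'$.
\item Mark every cell in which a wire of $X'$ crosses a wire of $Y'$. This reconnects the pieces of these wires into a set $Z$ of new wires, and changes no other wire. The new wires do not cross each other, and together they cross the same grid edges as $X'\cup Y'$. So $Z$ is a bundle with counting function $h_Z=h_{X'}+h_{Y'}$.
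\item Split $Z$ into bundles $Y_{I_1}$ and $X_{I_2}$ with counting functions $\lfloor h_Z/2\rfloor$ and $\lceil h_Z/2\rceil$.
\end{enumerate}

\begin{lemma}
Both invariants hold at every stage.
\end{lemma}

\begin{proof}
Consider a cell that remains unmarked. If its two wires belonged to different intervals, their order is unchanged. Otherwise the horizontal one was in $X_I$ and the vertical one in $Y_I$. The former is now in $X_{I_1}$ or $Z$, the latter is in $Z$ or $Y_{I_2}$, and they are not both in $Z$. This proves (I1).

The errors in (I2) for $X_{I_1}$ and $Y_{I_2}$ are at most $4\rho+1<4$. By~\eqref{eq:trig},
\[
(1-\rho)\,t_k(\tau_\alpha+\tau_\beta)=(1-\rho)\sin\varphi_k\cdot\tau_\mu=\tan\varphi_{k+1}\cdot\tau_\mu=2t_{k+1}\tau_\mu .
\]
The function $h_Z$ differs from this by at most $8(1-\rho)+2$. So the errors for $Y_{I_1}$ and $X_{I_2}$ are at most $4(1-\rho)+\frac32<4$.
\end{proof}

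Let $\delta_k$ be the pseudometric of Lemma~\ref{lem:wires} at stage $k$. A monotone path stays available when more cells are marked, so that lemma shows that $\delta_{k+1}\le\delta_k$. These functions take nonnegative integer values, so on each pair they are eventually constant. Let $\delta$ be their limit, and mark all cells that are marked at some stage. Then (a), (b), and the existence of the path in (c) hold. It remains to estimate $\delta$.

Put $H_I=h_{X_I}+h_{Y_I}$. The construction gives $H_I=H_{I_1}+H_{I_2}$ \emph{exactly}. By (I2) and~\eqref{eq:trig}, $H_I$ is within 8 of $(\lambda_\alpha-\lambda_\beta)/2$. For an endpoint $\theta$ of an interval of stage $k$, define
\[
B_\theta=\sum_{I\subseteq[\theta,\pi/3]}H_I-\sum_{I\subseteq[0,\theta]}H_I ,
\]
where $I$ runs over the intervals of stage $k$. The same function is obtained from any later stage. By merging sibling intervals, we can also write $B_\theta$ with at most $k+1$ terms. Since $\lambda_0+\lambda_{\pi/3}=6(x+y)$, it follows that
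\begin{equation}\label{eq:B}
\bigl|B_\theta-\lambda_\theta+3(x+y)\bigr|\le8(k+1).
\end{equation}

Let $v-u=(a,b)\ne(0,0)$ with $a,b\ge0$, and write $\Delta g=g(v)-g(u)$ for any function $g$. The vector $T(a,b)$ has some length $r\ge4$ and some direction $\psi\in[0,\pi/3]$. Choose $k$ with $4^k\le r<4^{k+1}$, and an endpoint $\theta$ of stage $k$ with $|\theta-\psi|\le\varphi_k$. Then $r\varphi_k^2=\Theta(1)$, so $\Delta\lambda_\theta=r\cos(\theta-\psi)=r-O(1)$. By~\eqref{eq:B},
\[
\Delta B_\theta=r-3(a+b)+O(\log r).
\]
At every stage $m\ge k$, Observation~\ref{obs:bundle} gives $\delta_m(u,v)=\sum_P|\Delta h_P|\ge\Delta B_\theta$. Therefore $\delta(u,v)\ge\Delta B_\theta$.

For the upper bound use stage $k$. The difference $\delta_k(u,v)-\Delta B_\theta$ is twice the sum of $|\Delta h_P|$ over the \emph{bad} bundles, those for which the sign of $\Delta h_P$ is opposite to the sign of $h_P$ in $B_\theta$. By (I2), $\Delta h_P$ is within 8 of $t_kr\sin(\alpha_P-\psi)$, where $\alpha_P$ is the endpoint associated with $P$. Write $|\alpha_P-\theta|=2j\varphi_k$; at most four bundles have the same integer $j$.

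For $j=0$, the number $t_kr\sin(\alpha_P-\psi)$ is $O(1)$ in absolute value. For $j\ge1$, it has the same sign as $h_P$ has in $B_\theta$, and its absolute value is $\Omega(jr\varphi_k^2)=\Omega(j)$. So there are $O(1)$ bad bundles, and each contributes $O(1)$. Hence
\[
\delta(u,v)\le\delta_k(u,v)\le\Delta B_\theta+O(1),
\]
which completes the proof of Theorem~\ref{thm:grid}.\qed

\section{Lower Bound for Unit Edges}\label{sec:lower}

In this section we show that the logarithm in Theorem~\ref{thm:upper} is unavoidable. We do not assume that a planar embedding of the graph is related to the positions of the points.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all sufficiently large $R$. Let $G$ be a planar graph with unit edges, and let $f$ map $[-R,R]^2$ to the vertices of $G$. If
\[
\bigl|\,|f(p)f(q)|_G-|pq|\,\bigr|\le E\qquad\text{for all }p,q\in[-R,R]^2,
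\]
then $E\ge c\log R$.
\end{theorem}

If every point of the plane is within a bounded distance of a vertex of $G$, we may let $f(p)$ be a vertex nearest to $p$. Thus the error in Theorem~\ref{thm:upper} cannot be $o(\log|uv|)$.

We may assume that $1\le E\le R/1000$. Let $W=R/4$. Define \emph{sources} $s_a=(100Ea,0)$ and \emph{targets} $p_b=(Eb,R)$, for the integers $a,b\ge0$ for which the first coordinate is at most $W$. The idea is that, as the source moves, a difference of two graph distances can change only a few times, whereas the corresponding Euclidean quantity changes continuously.

\begin{lemma}\label{lem:changes}
Let $uu'$ be an edge whose endpoints are within distance $2E$ of $f(p)$ for a target $p$. Then the sequence $g(a)=|f(s_a)u'|_G-|f(s_a)u|_G$ changes its value at most eight times.
\end{lemma}

\begin{proof}
We first show that shortest paths from a source to $u$ or $u'$ leave the square $Q=[0,W]\times[-W,0]$ at once. Let $s$ be a source and let $q\in Q$. The horizontal component of the unit vector from $p$ to $s$ is at most $1/4$ in absolute value, and its vertical component is negative. Convexity of the distance from $p$ therefore gives $|qp|\ge|sp|-|sq|/4$.

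Suppose that a shortest path from $f(s)$ to $u$ or $u'$ passes within distance $r$ of $f(q)$. The triangle inequality gives $|sq|+|qp|\le|sp|+7E+2r$, and so
\begin{equation}\label{eq:leave}
|sq|\le10E+3r .
\end{equation}

For $\sigma\subseteq Q$, let $N_r(\sigma)$ be the set of vertices within distance $r$ of $f(\sigma)$. If $\sigma$ is a connected union of segments and $r\ge2E$, then $N_r(\sigma)$ induces a connected subgraph. If $\sigma$ and $\sigma'$ are more than $r+r'+E$ apart, then $N_r(\sigma)$ and $N_{r'}(\sigma')$ are disjoint.

The values of $g$ lie in $\{-1,0,1\}$. If there are nine changes, then for some $t\in\{0,1\}$ the truth value of ``$g(a)\ge t$'' changes at least five times. The first, third, and fifth of these changes give three disjoint segments $\sigma_1,\sigma_2,\sigma_3$ between consecutive sources. They are at least $100E$ apart, and each has one endpoint with $g\ge t$ and one with $g<t$. The sets $C_i=N_{20E}(\sigma_i)$ are connected and pairwise disjoint, and contain neither $u$ nor $u'$. Let $C$ be their union. We find three more sets, each adjacent to all the $C_i$.

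For each $i$, take the endpoint $s$ of $\sigma_i$ with $g\ge t$ and a shortest path from $f(s)$ to $u$. By~\eqref{eq:leave} with $r=20E$, this path avoids $C_j$ for $j\ne i$. Keep its part after its last vertex in $C_i$. The union $A$ of the three parts is connected, avoids $C$, and is adjacent to each $C_i$. Define $A'$ in the same way from the other three endpoints and $u'$. By Observation~\ref{obs:exchange}, $A$ and $A'$ are disjoint.

Let $\sigma$ consist of the bottom side of $Q$ and the three vertical segments joining it to the left endpoints of $\sigma_1,\sigma_2,\sigma_3$. The set $N_{2E}$ of the bottom side avoids $C$. The set $N_{2E}$ of the $i$th vertical segment meets $C_i$ and no other $C_j$. Hence some component $B$ of $N_{2E}(\sigma)\setminus C$ is adjacent to each $C_i$. By~\eqref{eq:leave} with $r=2E$, a vertex of $N_{2E}(\sigma)$ on one of our six shortest paths is within distance $19E$ of the start of that path, and so belongs to $C$. Thus $B$ avoids $A\cup A'$.

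The sets $A,A',B$ and $C_1,C_2,C_3$ form a $K_{3,3}$ minor, contradicting planarity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $d(a,b)=|f(s_a)f(p_b)|_G$. The vertices $f(p_b)$ and $f(p_{b+1})$ are joined by a path with at most $2E$ edges. Apply Lemma~\ref{lem:changes} to each of these edges and add. The sequence $a\mapsto d(a,b+1)-d(a,b)$ changes its value at most $16E$ times. Consequently, there are at most $16W$ pairs $(a,b)$ with
\[
d(a+1,b+1)-d(a+1,b)-d(a,b+1)+d(a,b)\ne0 .
\]
On $[0,1]^2$ define
\[
\Psi(x,y)=d\Bigl(\Bigl\lfloor\frac{Wx}{100E}\Bigr\rfloor,\Bigl\lfloor\frac{Wy}{E}\Bigr\rfloor\Bigr),\qquad
\Phi(x,y)=\sqrt{W^2(x-y)^2+R^2}.
\]
Then $|\Psi-\Phi|\le102E$. Let $Z$ consist of the points $(100E(a+1)/W,\,E(b+1)/W)$ for the pairs above. On an open rectangle avoiding $Z$, all mixed differences of $\Psi$ vanish, so $\Psi$ is a function of $x$ plus a function of $y$. Moreover, $|\partial_x\partial_y\Phi|=W^2R^2/\Phi^3$ lies between $W/5$ and $W/4$. Lemma~\ref{lem:halasz}, with $\kappa=W/5$ and $N=\lceil16W\rceil$, gives $102E=\Omega(\log R)$.
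\end{proof}

\section{Euclidean Edge Lengths}\label{sec:euclid}

In this section each edge has its Euclidean length, as in~\cite{Biniaz}. The upper bound uses the random network of Aldous and Kendall~\cite{AK}; we show that it serves all pairs simultaneously.

\begin{theorem}\label{thm:euclid}
Let $S$ be a set of $n\ge2$ points in a square of area $n$. There is a plane graph of degree 3 containing $S$, with $O(n)$ Steiner points and total length $O(n)$, in which every pair of points of $S$ has additive error $O(\log n)$.
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $m=\lceil\sqrt n\rceil$. In the concentric square of side $3m$, draw the unit grid, and join each point of $S$ to a grid line by a horizontal segment of length at most 1. Add the parts inside this square of a Poisson line process with the isometry-invariant intensity $dp\,d\theta$. Place a vertex at each intersection. The expected number of vertices and the expected total length are $O(n)$, so both are $O(n)$ with probability at least $1/2$.

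Fix $u,v\in S$, and choose coordinates with $u=(0,0)$ and $v=(d,0)$. Let $L=100\log n$, and let $j$ range over the integers with $L\le4^j\le8m$. Among the random lines $y=c+sx$ with $c,s>0$ and $4^j\le c/s<4^{j+1}$, let $y=c_j+s_jx$ minimize $cs$, and put $\xi_j=c_js_j$.

The $\xi_j$ are independent. For $t\le L$, the admissible pairs $(c,s)$ with $cs\le t$ have area $t\ln2$ and satisfy $s\le1$. The intensity in these coordinates is $(1+s^2)^{-3/2}$, so $\Pr[\xi_j>t]\le e^{-t/5}$. Hence $\mathbb E\,e^{\min(\xi_j,L)/10}\le2$. There are at most $\log n$ indices, so Markov's inequality shows that $\sum_j\xi_j<L$, except with probability at most $ne^{-L/10}\le n^{-3}$.

Assume that $\sum_j\xi_j<L$, and let $F(x)=\min_j(c_j+s_jx)$. This function is concave, its slopes lie in $(0,1]$, and $F(0)=O(L)$. For $4^j\le x\le4^{j+1}$,
\[
F'(x)\le F(x)/x\le5s_j\le5\cdot2^{-j}\sqrt{\xi_j}.
\]
Therefore $\int_0^d(F')^2\le4L+75\sum_j\xi_j=O(L)$.

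Construct $\tilde F$ symmetrically from $v$. The graph of $\min(F,\tilde F)$ over $[0,d]$ has length $d+O(L)$. By the Cauchy--Schwarz inequality its height is $O(L+\sqrt{dL})$, so it stays inside the large square and belongs to the network. Its ends are within $O(L)$ of $u$ and $v$, and are joined to them, using the unit grid, by paths of length $O(L)$. By the union bound, with probability at least $1-1/n$ this works for all pairs.

Finally, apply the degree reduction of Biniaz \emph{et al.}~\cite[Section~5]{Biniaz}: replace each vertex by a tiny convex polygon meeting its incident edges, and join each point of $S$ to its polygon by one edge. The number of vertices grows by a constant factor, and all lengths change by an arbitrarily small amount.
\end{proof}

\begin{theorem}\label{thm:average}
Fix $K\ge1$, and let $n=m^2$ be sufficiently large. In every connected geometric graph of total length at most $Kn$ that contains $\{1,\dots,m\}^2$, the average additive error over the pairs of these points is $\Omega((\log n)/K)$.
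\end{theorem}

\begin{proof}
Let $E$ be the average error. Choose $p\in[m/3,2m/3]^2$, a direction $\theta$, and $r\in[m/5,m/4]$ uniformly and independently. Let $q$ be the point at distance $r$ from $p$ in direction $\theta$. Let $\gamma$ go from $p$ to the nearest grid point, along a shortest path of the graph to the grid point nearest $q$, and then to $q$. Each pair of grid points is used with probability $O(n^{-2})$, so the expected value of $|\gamma|-r$ is $O(E+1)$.

Parametrize $\gamma$ by length, and let $\alpha\in[0,\pi]$ be the angle between its tangent and $\theta$. Then $\int\alpha^2\le5\int(1-\cos\alpha)=5(|\gamma|-r)$. For $1\le j\le J=\lfloor\log_4(m/6)\rfloor$ put
\[
\epsilon_j=\int_{I_j}\alpha^2,\qquad \eta_j=\sum_{i\le j}2^{i-j}\epsilon_i ,
\]
where $I_1=[0,4]$ and $I_j=[4^{j-1},4^j]$ for $j\ge2$. Thus $\mathbb E\sum_j\eta_j=O(E+1)$.

Let $\eta=1/(408K)$, and suppose that $\eta_j\le\eta$. By two applications of the Cauchy--Schwarz inequality, up to time $4^j$ the curve deviates from the line $pq$ by at most
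\[
\sum_{i\le j}2^i\sqrt{\epsilon_i}\le2^j\sqrt{2\eta}.
\]
Also, $\alpha\le2^{1-j}\sqrt\eta$ on all of $I_j$ except for a set of length at most $4^{j-1}$. Consider the rectangle centered at $p$ with half-length $4^j$ in direction $\theta$ and half-width $2^j\sqrt{2\eta}$. It therefore contains pieces of edges, of total length at least $4^j/2$, that make an angle at most $2^{1-j}\sqrt\eta$ with $\theta$.

Averaging over $p$ and $\theta$, the expected total length of such pieces is at most
\[
Kn\cdot2^{1-j}\sqrt\eta\cdot\frac{4\cdot8^j\sqrt{2\eta}}{n/9}<102K\eta\,4^j .
\]
Hence $\Pr[\eta_j\le\eta]\le204K\eta=1/2$, and $\mathbb E\,\eta_j\ge\eta/2$. Summing over $j$ gives $E+1=\Omega(J/K)$.
\end{proof}

\section{Final Remarks}\label{sec:final}

After subdividing and rescaling, Theorem~\ref{thm:lower} rules out bounded error for every planar graph whose edge lengths are integer multiples of a common unit. With unrestricted lengths the answer changes. The idea of varying the lengths from row to row is due to Burago and Ivanov~\cite{BI}. The new point below is that one plane graph can handle all directions.

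\begin{theorem}\label{thm:weights}
The edges of the grid graph on $\Z^2$ can be given weights in $[0,2\sqrt2]$ so that every pair of vertices has additive error $O(1)$.
\end{theorem}

\begin{proof}
For real $x$ let $t(x)=\xi/\sqrt{1+\xi^2}$, where $\xi$ is twice the distance from $x$ to $\Z$. For $0\le p\le1/\sqrt2$ let $g_p(x)=\sqrt2-\max(t(x),p)$. The mean of $g_p$ over a period is $\sqrt{1-p^2}$: both have derivative $-p/\sqrt{1-p^2}$ in $p$, and they agree at $p=1/\sqrt2$.

The function $g_p$ is continuous, and its derivative has total variation $O(1)$ over a period, uniformly in $p$. So its $\ell$th Fourier coefficient is $O(\ell^{-2})$. Its sum over $2^k$ equally spaced points of a period is therefore $2^k\sqrt{1-p^2}+O(2^{-k})$.

For $j\in\Z$ with 2-adic expansion $\sum_i j_i2^i$, put $x_j=\sum_i j_i2^{-i-1}$. An aligned block of $2^k$ consecutive integers gives $2^k$ equally spaced points. Every interval $J$ of integers is a disjoint union of aligned blocks, at most two of each size. Hence
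\begin{equation}\label{eq:rows}
\sum_{j\in J}g_p(x_j)=|J|\sqrt{1-p^2}+O(1).
\end{equation}

Let $w_j=\sqrt2-t(x_j)\in[1/\sqrt2,\sqrt2]$. Form a plane graph $H$ from the grid as follows. Vertical edges between heights $j$ and $j+1$ have length $w_j$. Horizontal edges between abscissas $i$ and $i+1$ have length $w_i$. The center of each cell is joined to its four corners by edges of length $1/\sqrt2$.

By symmetry it suffices to consider $v-u=(a,b)$ with $0\le a\le b$ and $b>0$. Define $\beta_p$ on $\Z^2$ to increase by $p$ with each step to the right, and by $g_p(x_j)$ with each step up from height $j$. Its change along a grid edge is at most the length of that edge, and its change between any two corners of a cell is at most $\sqrt2$. By~\eqref{eq:rows},
\[
|uv|_H\ge\beta_p(v)-\beta_p(u)=pa+b\sqrt{1-p^2}+O(1).
\]
Taking $p=a/|uv|$ gives $|uv|_H\ge|uv|-O(1)$.

Conversely, among the $b$ rows between $u$ and $v$, cross diagonally the $a$ rows with the smallest values $t(x_j)$, and cross the others vertically. Choose $p\in[0,1/\sqrt2]$ with $t(x_j)\le p$ in the former rows and $t(x_j)\ge p$ in the latter. This path has length exactly $\beta_p(v)-\beta_p(u)$, which is at most $|uv|+O(1)$.

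It remains to simulate $H$, enlarged by a factor 4, in the grid. Represent the vertex $(i,j)$ by $(4i,4j)$ and its four neighbors. Represent the center of the cell $(i,j)$ by the block $\{4i+1,4i+2,4i+3\}\times\{4j+1,4j+2,4j+3\}$. Edges inside these sets get weight 0, and edges leaving a block get weight $2\sqrt2$. The remaining edges form one path of two edges for each grid edge of $H$; give each of the two edges twice the length of that edge of $H$.

The middle vertex of such a path is adjacent to two blocks. This creates no shortcut, since each of these blocks is already joined to both ends of the path by edges of the same weight. So distances between the representing sets are four times those in $H$. Every grid vertex is within $O(1)$ of such a set.
\end{proof}

Two questions remain. We do not know whether finitely many incommensurable edge lengths suffice for bounded error in a planar graph. We also do not know whether Theorem~\ref{thm:average} holds when the bound on the total length is replaced by planarity and a linear number of vertices.

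\appendix
\section{Proof of Lemma~\ref{lem:halasz}}\label{app}

Let $F=\Psi-\Phi$. Call a dyadic rectangle $Q$ \emph{empty} if its interior avoids $Z$. Let $\chi_Q$ be its Haar function, equal to $1$ on its lower left and upper right quarters, $-1$ on the other two quarters, and $0$ outside $Q$. If $Q$ is empty, then $\int\Psi\chi_Q=0$. The integral $\int\Phi\chi_Q$ is the integral, over one quarter of $Q$, of a mixed difference of $\Phi$ across a rectangle of area $|Q|/4$. So every empty $Q$ satisfies
\begin{equation}\label{eq:haar}
\frac{\kappa|Q|^2}{16}\le\Bigl|\int F\chi_Q\Bigr|\le\frac{3\kappa|Q|^2}{16}.
\end{equation}

Choose $n$ with $2N\le2^n<4N$. For $0\le j\le n$, partition the square into $2^n$ dyadic rectangles of size $2^{-j}\times2^{j-n}$. At least half are empty. Let $f_j$ be the sum of their Haar functions, with signs chosen so that all terms of $\int Ff_j$ are positive. By~\eqref{eq:haar},
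\[
\int Ff_j\ge\kappa2^{-n}/32 .
\]

Let $j_1<\dots<j_k$ with $k\ge2$, and put $d=j_k-j_1$. On each dyadic rectangle $Q$ of size $2^{-j_k}\times2^{j_1-n}$, the product $f_{j_1}\cdots f_{j_k}$ is $0$ or $\pm\chi_Q$, and it is nonzero only if $Q$ is empty. Thus the product has integral zero, and~\eqref{eq:haar} gives
\[
\Bigl|\int Ff_{j_1}\cdots f_{j_k}\Bigr|\le\frac{3\kappa\,2^{-n-d}}{16}.
\]

Let $\gamma=1/16$ and $P=\prod_{j=0}^n(1+\gamma f_j)$. Then $P\ge0$ and $\int P=1$, so $\int|P-1|\le2$. Expand the product, and group the terms of degree at least 2 by $j_1$ and $d$. We obtain
\begin{align*}
2\sup|F|\ge\int F(P-1)
&\ge(n+1)\kappa2^{-n}\Bigl(\frac\gamma{32}-\frac{3\gamma^2}{16}\sum_{d\ge1}2^{-d}(1+\gamma)^{d-1}\Bigr)\\
&=(n+1)\kappa2^{-n}\Bigl(\frac1{512}-\frac1{1280}\Bigr)
\ge\frac{\kappa\log N}{4000\,N}.
\end{align*}
This proves the lemma.\qed

\end{document}
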